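\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{assum}{Assumption}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\lc}[1]{\langle #1\rangle}
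\providecommand{\keywords}[1]{\noindent\textbf{Keywords:} #1}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Noise-induced explosion for the stochastic wave equation:\\ An Osgood criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when multiplicative space-time white noise makes the solution of the one-dimensional wave equation $\partial_t^2X=\partial_x^2X+\sigma(X)\dot W$ explode. Under a monotonicity and a doubling condition on the growth of $\sigma$, every nontrivial solution explodes almost surely if $\int_1^\infty\mathrm{d}y/|\sigma(y)|<\infty$, and is almost surely global otherwise. In particular, $\sigma(y)=|y|^\gamma$ causes explosion for every $\gamma>1$, and $\sigma(y)=y\log^a(e+|y|)$ does so exactly when $a>1$. The proof applies It\^o's formula to a multiscale functional of the forward state of the equation, with a light-cone coordinate in the role of time.
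\end{abstract}

\keywords{Stochastic wave equation; stochastic Volterra equation; explosion; forward state process.}

\section{Introduction}\label{sec_intro}

Superlinear noise can drive the solution of a stochastic equation to infinity in finite time. The growth needed for this depends on the equation. We consider the wave equation
\begin{equation}\label{eq_wave}
\partial_t^2X=\partial_x^2X+b(X)+\sigma(X)\dot W,\qquad X(0,\cdot)=u_0,\quad \partial_tX(0,\cdot)=v_0,
\end{equation}
on $\bH:=[0,\infty)\times\bR$, where $\dot W$ is space-time white noise and $b,\sigma$ are locally Lipschitz. Its mild form is the stochastic Volterra equation
\begin{equation}\label{eq_mild}
X(z)=\varphi(z)+\frac12\int_{\Delta(z)}\{b(X)\rd z'+\sigma(X)\rd W\},\qquad z\in\bH,
\end{equation}
where $\Delta(z)$ is the backward light cone of $z$ and $\varphi$ is the free wave with data $(u_0,v_0)$. Our main interest is the case $b=0$, in which only the noise can cause explosion.

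Two related equations are well understood. The scalar equation $\mathrm{d}X=\sigma(X)\rd B$ never explodes. For the heat equation $\partial_tX=\partial_x^2X+X^\gamma\dot W$ on a bounded one-dimensional domain, solutions are global for $1\le\gamma\le3/2$ \cite{Mu91,Sa25} and explode with positive probability for $\gamma>3/2$ \cite{Mu00,MuSo93}. These results rest on the positivity of solutions.

The wave equation does not preserve positivity and has no comparison principle. Mueller \cite{Mu97} proved global existence when $\sigma$ grows at most like $|y|(\log|y|)^a$ with $a<1/2$. In one dimension, the results of Millet and Sanz-Sol\'e \cite{MiSa21} reach all $a<1$. Gomez, Lee, Mueller, Neuman and Salins \cite{GLMNS17} studied the ordinary equation $\ddot X=|X|^\gamma\dot B$ as a first step towards the blow-up problem for \eqref{eq_wave}, and proved that it explodes for $\gamma>1$. The question for the wave equation remained: \emph{Can the noise alone make the solution explode, and what growth of $\sigma$ does this take?}

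A scaling heuristic suggests an answer. Write $|\sigma(y)|\approx|y|L(|y|)$. At height $r$ the equation resembles a linear one whose time scale is $1/L(r)$. If the solution doubles in that time, it explodes exactly when $\sum_k1/L(2^k)<\infty$, that is, when
\begin{equation}\label{eq_Osgood}
\int_1^\infty\frac{\mathrm{d}r}{rL(r)}<\infty.
\end{equation}
The difficulty is to show that the solution does keep doubling. Growth of moments is not enough, as the scalar equation shows.

We use an idea from the work of Hamaguchi and Wang \cite{HaWa22} on linear-quadratic control of stochastic Volterra equations; see also \cite{ViZh19,Wa18}. They supplement the state, which need not be a semimartingale, with the \emph{forward state}: the future solution that would result if all inputs were switched off now. The forward state is a semimartingale and has a flow property. They apply It\^o's formula to quadratic forms of it, and then choose the form to suit the problem. Since they take expectations, the martingale part plays no role there. We keep that part, and look for a form whose It\^o correction dominates it.

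Take the light-cone coordinate $\eta=(t-x)/\sqrt2$ as time. Up to an additive constant, the forward state is then a single function $f$ of $\xi=(t+x)/\sqrt2$, and the noise acts by adding step functions to $f$. Our quadratic form is
\begin{equation*}
Q(f)=\sum_{j=1}^J\frac1{r_j}\int|f(\xi+r_j)-f(\xi)|^2\rd\xi,\qquad r_1\gg r_2\gg\dots\gg r_J.
\end{equation*}
A step looks the same at every scale, so each of the $J$ terms contributes equally to the It\^o correction. We add a term that detects thin spikes of $f$, and show that at most one scale then contributes significantly to the martingale part. For large $J$ the functional therefore grows like the squared norm of a high-dimensional Brownian motion.

We obtain three results.
\begin{itemize}
\item[(i)] If \eqref{eq_Osgood} fails, the solution is global, even with a drift of size $|y|L(|y|)^2$ (Theorem \ref{theo_global}).
\item[(ii)] If \eqref{eq_Osgood} holds and $b=0$, every nontrivial solution explodes almost surely (Theorem \ref{theo_as}).
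\item[(iii)] In the latter case, explosion has positive probability in every light cone where the noise is active, however small the cone is (Theorem \ref{theo_local}).
\end{itemize}

Result (i) extends the one-dimensional theory of \cite{MiSa21,Mu97} to the critical exponent $a=1$ and to iterated logarithmic corrections of it. It places no restriction on the growth of the local Lipschitz constants. Its proof bounds the times between successive levels from below, a scheme that Salins \cite{Sa22} used for reaction-diffusion equations under an Osgood condition on the drift.

Results (ii) and (iii) are the main ones. The closest earlier work is \cite{GLMNS17}, which has no space variable. Foondun and Nualart \cite{FoNu22} proved non-existence results for \eqref{eq_wave} in which the drift causes the blow-up, and Chow \cite{Ch09} proved blow-up of second moments for nonlinear stochastic wave equations. We know of no earlier proof of pathwise explosion for \eqref{eq_wave} with $b=0$, for any $\sigma$. Light-cone coordinates are classical for this equation \cite{CaNu88,Wa86}, and our last step is a Lyapunov test in the manner of Khasminskii \cite{Kh60}. The new ingredients are the functional and the estimates in Lemmas \ref{lemm_one_scale} and \ref{lemm_drift}.

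Section \ref{sec_max} defines the maximal solution and its forward states, and states (i). Section \ref{sec_Lyap} constructs the functional. Section \ref{sec_expl} states (ii) and (iii) and deduces the criterion. Appendix \ref{app} proves the three theorems.

\subsection*{Notation}

$W$ is a white noise on $\bH$, defined on a complete probability space, and $\|\cdot\|_p$ is the norm of $L^p(\bP)$. The Lebesgue measure of a set $A$ is $|A|$. For $z=(t,x)\in\bH$, put
\begin{equation*}
\Delta(z):=\{(s,y)\in\bH: |y-x|\le t-s\},\qquad
\varphi(z):=\frac{u_0(x+t)+u_0(x-t)}2+\frac12\int_{x-t}^{x+t}v_0(y)\rd y.
\end{equation*}
We write $\lc{\xi,\eta}$ for the point with $(t+x)/\sqrt2=\xi$ and $(t-x)/\sqrt2=\eta$. Thus $\bH=\{\xi+\eta\ge0\}$,
\begin{equation*}
\Delta\lc{\xi,\eta}=\{\lc{\xi',\eta'}\in\bH:\xi'\le\xi,\ \eta'\le\eta\},\qquad \varphi\lc{\xi,\eta}=F(\xi)+G(\eta)
\end{equation*}
for suitable functions $F$ and $G$. The completed $\sigma$-fields generated by the noise in $\{s\le t\}$ and in $\{\eta'\le\eta\}$ are $\cF_t$ and $\cG_\eta$. Stochastic integrals are those of Walsh \cite{Wa86}. The letter $C$ denotes constants that may change from line to line.

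\section{Maximal solutions and forward states}\label{sec_max}

The following conditions are in force everywhere.

\begin{assum}\label{assum_basic}
The functions $b,\sigma:\bR\to\bR$ are locally Lipschitz. The data are deterministic, $u_0$ is continuous, and $v_0$ is locally integrable. In particular, $F$ and $G$ are continuous.
\end{assum}

For $N\in\bN$, let $\sigma_N(y):=\sigma((-N)\vee(y\wedge N))$, and define $b_N$ likewise. These coefficients are bounded and Lipschitz. Picard iteration therefore gives a unique continuous $(\cF_t)$-adapted solution $X_N$ of \eqref{eq_mild} with coefficients $(b_N,\sigma_N)$, and $X_N(z)$ is measurable with respect to the noise in $\Delta(z)$; see \cite{CaNu88,Wa86}.

It follows that $\sigma_N(X_N)$ is predictable for both $(\cF_t)$ and $(\cG_\eta)$. Its stochastic integral over a bounded Borel set $A$ is the same in both filtrations. Indeed, both integrals are $L^2$-limits of the sums $\sum_i\sigma_N(X_N(z_i))W(A\cap R_i)$, where the $R_i\subset\bH$ are the squares of a fine grid in $(\xi,\eta)$ and $z_i$ is the lowest vertex of $R_i$.

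\begin{lemm}\label{lemm_local}
Almost surely, for all $N,N'\in\bN$ and $z\in\bH$, the inequality $\max_{\Delta(z)}|X_N|<N\wedge N'$ implies that $X_{N'}=X_N$ on $\Delta(z)$.
\end{lemm}

\begin{proof}
The inequality is an open condition on $z$, so it suffices to treat rational $z$, and hence a fixed $z$. Let $\tau$ be the first time at which $|X_N|\ge N\wedge N'$ somewhere in $\Delta(z)$. Before $\tau$, the field $X_N$ solves the equation with coefficients $(b_{N'},\sigma_{N'})$ in $\Delta(z)$. Gronwall's inequality shows that the bounded function
$t\mapsto\sup_{x:(t,x)\in\Delta(z)}\bE[|X_N(t,x)-X_{N'}(t,x)|^2\1_{\{t<\tau\}}]$
vanishes.
\end{proof}

\begin{defi}
The \emph{domain of existence} is
\begin{equation*}
\cD:=\Bigl\{z\in\bH:\max_{\Delta(z)}|X_N|<N\text{ for some }N\Bigr\}.
\end{equation*}
The \emph{maximal solution} is $X:=\lim_NX_N$ on $\cD$, and the \emph{explosion time} at $x$ is $\sT(x):=\sup\{t:(t,x)\in\cD\}$.
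\end{defi}

\begin{rem}
The set $\cD$ is open in $\bH$, contains $\{t=0\}$, and contains $\Delta(z)$ whenever it contains $z$. Hence $\cD=\{t<\sT(x)\}$, and either $\sT\equiv\infty$ or $\sT$ is finite, positive and $1$-Lipschitz. If $z\notin\cD$, then $X$ is unbounded on $\Delta(z)\cap\cD$. Indeed, for large $N$, an earliest point of $\Delta(z)$ at which $|X_N|=N/2$ belongs to $\cD$.

The proof of Lemma \ref{lemm_local} also compares $X_{N'}$ with any continuous adapted solution of \eqref{eq_mild}. Thus such a solution exists on all of $\bH$ if and only if $\sT\equiv\infty$ a.s., and it is then unique.
\end{rem}

Following \cite{HaWa22}, we define the forward state by
\begin{equation*}
\Theta_N(z,t):=\varphi(z)+\frac12\int_{\Delta(z)\cap\{s\le t\}}\{b_N(X_N)\rd z'+\sigma_N(X_N)\rd W\}.
\end{equation*}
It has a jointly continuous version by Lemma \ref{lemm_maximal}, and it equals $X_N(z)$ once $t$ reaches the time coordinate of $z$. For every stopping time $\tau$ we have the flow property
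\begin{equation}\label{eq_flow}
X_N(z)=\Theta_N(z,\tau)+\frac12\int_{\Delta(z)\cap\{s>\tau\}}\{b_N(X_N)\rd z'+\sigma_N(X_N)\rd W\}.
\end{equation}
This allows us to restart the equation without using the velocity $\partial_tX_N$, which is only a distribution. It leads to our first theorem.

\begin{theo}\label{theo_global}
Let $L:[0,\infty)\to[1,\infty)$ be nondecreasing with $\int_1^\infty\frac{\mathrm{d}r}{rL(r)}=\infty$. Suppose that, for some $K>0$ and all $y\in\bR$,
\begin{equation*}
|\sigma(y)|\le K(1+|y|)L(|y|),\qquad |b(y)|\le K(1+|y|)L(|y|)^2.
\end{equation*}
Then $\sT\equiv\infty$ almost surely.
\end{theo}

\begin{proof}
The proof is in Appendix \ref{app_global}.
\end{proof}

For explosion we take $b=0$ and use the forward state in light-cone time,
\begin{equation*}
\widehat\Theta_N(z,\eta):=\varphi(z)+\frac12\int_{\Delta(z)\cap\{\eta'\le\eta\}}\sigma_N(X_N)\rd W.
\end{equation*}
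For $z=\lc{\xi,\eta_1}$ with $\eta_1\ge\eta$, it is given by
\begin{equation}\label{eq_forward_lc}
\widehat\Theta_N(z,\eta)=
\begin{cases}
X_N\lc{\xi,\eta}+G(\eta_1)-G(\eta),&\xi+\eta\ge0,\\
\varphi(z),&\xi+\eta<0.
\end{cases}
\end{equation}
Up to a constant, it is therefore the profile $f_\eta:=X_N\lc{\cdot,\eta}$. The increments of this profile are continuous $(\cG_\eta)$-martingales: for $-\eta_0\le\xi<\xi'$ and $\eta\ge\eta_0$,
\begin{equation}\label{eq_increment}
f_\eta(\xi')-f_\eta(\xi)=f_{\eta_0}(\xi')-f_{\eta_0}(\xi)+\frac12\int_{\eta_0}^\eta\!\int_\xi^{\xi'}\sigma_N(f_{\eta'}(\zeta))\,W(\mathrm{d}\zeta,\mathrm{d}\eta').
\end{equation}

\section{Multiscale Lyapunov functionals of the forward state}\label{sec_Lyap}

In this section and the next we also impose the following conditions.

\begin{assum}\label{assum_growth}
We have $b=0$. There are constants $\kappa\in\{0,1\}$ and $D,K_0\ge1$, and a continuous nondecreasing function $L:[0,\infty)\to[0,\infty)$, positive on $(0,\infty)$, such that
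\begin{equation*}
L(2r)\le DL(r),\qquad K_0^{-1}\bigl(\kappa+|y|L(|y|)\bigr)\le|\sigma(y)|\le K_0\bigl(\kappa+|y|L(|y|)\bigr)
\end{equation*}
for all $r\ge0$ and $y\in\bR$.
\end{assum}

\begin{rem}
Examples are $|y|^\gamma$, $y|y|^{\gamma-1}$ and $1+|y|^\gamma$ with $\gamma\ge1$, and $y\log^a(e+|y|)$ with $a\ge0$. The function $\sigma$ itself need not be monotone or convex. Under Assumption \ref{assum_growth}, condition \eqref{eq_Osgood} is equivalent to $\int_1^\infty\mathrm{d}y/|\sigma(y)|<\infty$.
\end{rem}

\subsection{Preliminaries}

We first replace $\sigma^2$ by a convex function. Let $\Phi$ be the even $C^2$ function with $\Phi(0)=\Phi'(0)=0$ and $\Phi''(y)=L(|y|)^2$, and put $q:=8D^2$. On $[0,\infty)$ the function $\Phi'$ is convex, and $\Phi(y)\ge y^2L(y/2)^2/8$. Hence
\begin{equation}\label{eq_Phi}
2\Phi(y)\le y\Phi'(y)\le y^2\Phi''(y)=y^2L(y)^2\le q\Phi(y),\qquad y\ge0.
\end{equation}
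In particular,
\begin{equation}\label{eq_doubling}
\Phi(\lambda y)\le\lambda^q\Phi(y)\quad(\lambda\ge1),\qquad \Phi(y+y')\le2^q\{\Phi(y)+\Phi(y')\}.
\end{equation}
Moreover, there is $K\ge1$ such that $\varrho:=\sigma^2/4$ satisfies
\begin{equation}\label{eq_rho}
K^{-1}(\kappa+\Phi)\le\varrho\le K(\kappa+\Phi).
\end{equation}
Let $\Phi^{-1}$ be the inverse of $\Phi$ on $[0,\infty)$, and let $\psi:=(\Phi^{-1})^2$. Since $\Phi'(y)/y$ is nondecreasing on $(0,\infty)$, the function $s\mapsto\Phi(\sqrt s)$ is convex, and its inverse $\psi$ is concave. Differentiating and using \eqref{eq_Phi}, we get, for $a>0$,
\begin{equation}\label{eq_psi}
\psi'(\Phi(a))=\frac{2a}{\Phi'(a)},\qquad
\psi''(\Phi(a))\ge-\frac{2a\Phi''(a)}{\Phi'(a)^3}\ge-\frac q{\Phi'(a)^2}.
\end{equation}

Next we fix the scales. Put $J:=\lceil500K^2q^3\rceil$ and $k:=\lceil2^{q+1}J^2\rceil$, and choose $\theta\in(0,1)$ so small that
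\begin{equation}\label{eq_theta}
(2k+1)\theta\le1,\qquad 2\theta^{1/(2q)}\le\frac1J,\qquad (2k)^qJ\theta^{1/2}\le\frac1{2J^2}.
\end{equation}
These numbers do not depend on the parameter $\ep>0$ below, whose only purpose is to keep the argument of $\psi$ away from zero.

\begin{defi}
Let $I$ be a compact interval of positive length, and let $f$ be a bounded Borel function on $I$. For $1\le j\le J$, put
\begin{equation*}
r_j:=\theta^j|I|,\qquad I^j:=\{\xi\in I:\xi+r_j\in I\},\qquad \nabla_jf(\xi):=f(\xi+r_j)-f(\xi)\quad(\xi\in I^j).
\end{equation*}
Define
\begin{gather*}
Q_I(f):=\sum_{j=1}^J\frac1{r_j}\int_{I^j}|\nabla_jf|^2\rd\xi,\qquad
S_I(f):=\Phi(\ep)+\frac1J\sum_{j=1}^J\frac1{r_j}\int_{I^j}\Phi(\nabla_jf)\rd\xi,\\
V_I(f):=Q_I(f)+\psi(S_I(f)).
\end{gather*}
\end{defi}

By \eqref{eq_increment}, the noise at $\zeta$ moves the profile in the direction of the step $e_\zeta:=\1_{[\zeta,\infty)}$. For a functional $V$, let $\partial_\zeta V(f)$ and $\partial^2_\zeta V(f)$ denote the first two derivatives of $\lambda\mapsto V(f+\lambda e_\zeta)$ at $\lambda=0$. Note that $\nabla_je_\zeta=\1_{[\zeta-r_j,\zeta)}$. We set
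\begin{equation*}
d_j(\zeta):=\frac1{r_j}\int_{I^j\cap[\zeta-r_j,\zeta)}\nabla_jf\rd\xi.
\end{equation*}

\begin{lemm}\label{lemm_derivatives}
Both derivatives of $V_I$ vanish for $\zeta\notin I$. For $\zeta\in I$,
\begin{equation*}
|\partial_\zeta V_I(f)|\le2\Bigl|\sum_{j=1}^Jd_j(\zeta)\Bigr|+2q\sqrt{V_I(f)},\qquad
\partial_\zeta^2V_I(f)\ge2J\1_{\{\operatorname{dist}(\zeta,\partial I)\ge\theta|I|\}}-q^3.
\end{equation*}
\end{lemm}

\begin{proof}
Let $\nu$ be the measure on pairs $(j,\xi)$ with density $(Jr_j)^{-1}\1_{I^j\cap[\zeta-r_j,\zeta)}(\xi)$. Its total mass $|\nu|$ is at most $1$. It is $0$ if $\zeta\notin I$, and it is $1$ if $\zeta\in I$ and $\operatorname{dist}(\zeta,\partial I)\ge\theta|I|$. Write $S=S_I(f)=\Phi(a)$ with $a>0$, so that $a^2\le V_I(f)$. Put $Z:=\int\Phi'(\nabla_jf(\xi))\rd\nu$. Then
\begin{equation*}
\partial_\zeta V_I(f)=2\sum_jd_j(\zeta)+\psi'(S)Z,\qquad
\partial^2_\zeta V_I(f)=2J|\nu|+\psi'(S)\int\Phi''(\nabla_jf)\rd\nu+\psi''(S)Z^2.
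\end{equation*}
Treating the cases $|y|\le a$ and $|y|>a$ separately, we obtain $|\Phi'(y)|\le\Phi'(a)+q\Phi(y)/a$ from \eqref{eq_Phi}. Since $\int\Phi(\nabla_jf)\rd\nu\le S$, it follows that
\begin{equation*}
|Z|\le\Phi'(a)+q\Phi(a)/a\le(1+q/2)\Phi'(a)\le q\Phi'(a).
\end{equation*}
Now \eqref{eq_psi} gives $|\psi'(S)Z|\le2qa$ and $\psi''(S)Z^2\ge-q^3$. The term containing $\Phi''$ is nonnegative.
\end{proof}

The Cauchy--Schwarz inequality gives $|\sum_jd_j|^2\le JV_I(f)$. The next lemma, which is the core of the argument, removes the factor $J$ after averaging against the intensity of the noise.

\begin{lemm}\label{lemm_one_scale}
For $w=1$ and for $w=\Phi(f)$,
\begin{equation}\label{eq_one_scale}
\int_Iw\Bigl|\sum_{j=1}^Jd_j\Bigr|^2\rd\zeta\le4V_I(f)\int_Iw\rd\zeta.
\end{equation}
Consequently,
\begin{equation}\label{eq_local_bracket}
\int_I(\kappa+\Phi(f(\zeta)))|\partial_\zeta V_I(f)|^2\rd\zeta\le16q^2V_I(f)\int_I(\kappa+\Phi(f))\rd\zeta.
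\end{equation}
\end{lemm}

\begin{proof}
Put $v:=\sqrt{V_I(f)}>0$ and $A:=\int_Iw$. We may assume that $A>0$. Let $\|\cdot\|$ be the norm of $L^2(I,w\rd\zeta/A)$. Let $\omega_j\le1$ be the supremum of $A^{-1}\int_Ew$ over intervals $E\subset I$ of length $r_j$. The Cauchy--Schwarz inequality and Fubini's theorem give
\begin{equation}\label{eq_concentration}
\|d_j\|^2\le\frac1{r_j}\int_{I^j}|\nabla_jf(\xi)|^2\Bigl(\frac1A\int_\xi^{\xi+r_j}w\rd\zeta\Bigr)\rd\xi\le\omega_jv^2.
\end{equation}
If $w=1$, then $\omega_j\le\theta\le J^{-2}$, and \eqref{eq_one_scale} follows. Now let $w=\Phi(f)$. We compare each scale with
\begin{equation*}
r_*:=A/\Phi(v).
\end{equation*}

\underline{Coarse scales: $r_j\ge\theta^{-1/2}r_*$.} The number $|d_j(\zeta)|$ is at most the sum of two terms $r_j^{-1}\int_E|f|$ with $E\subset I$ and $|E|\le r_j$. By Jensen's inequality and $\Phi(0)=0$, each term is at most $\Phi^{-1}(A/r_j)$. By \eqref{eq_doubling},
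\begin{equation*}
A/r_j\le\theta^{1/2}\Phi(v)\le\Phi(\theta^{1/(2q)}v).
\end{equation*}
Hence $\|d_j\|\le2\theta^{1/(2q)}v\le v/J$.

\underline{Fine scales: $r_j\le\theta^{1/2}r_*$.} Let $E\subset I$ be an interval of length $r_j$. Since $(2k+1)r_j\le|I|$, either $E+ir_j\subset I$ for all $1\le i\le k$, or $E-ir_j\subset I$ for all such $i$. The two cases are symmetric, so assume the first. For $\xi\in E$ and $1\le i\le k$, telescoping gives
\begin{equation*}
|f(\xi)|\le|f(\xi+ir_j)|+k\max_{0\le l<k}|\nabla_jf(\xi+lr_j)|.
\end{equation*}
By \eqref{eq_doubling},
\begin{equation*}
\Phi(f(\xi))\le2^q\Phi(f(\xi+ir_j))+(2k)^q\sum_{l=0}^{k-1}\Phi(\nabla_jf(\xi+lr_j)).
\end{equation*}
Integrate over $E$ and average over $i$. The translates of $E$ have disjoint interiors, and $S_I(f)\le\Phi(v)$. Therefore
\begin{equation*}
\int_E\Phi(f)\le\frac{2^q}kA+(2k)^q\int_{I^j}\Phi(\nabla_jf)
\le\frac{2^q}kA+(2k)^qJr_j\Phi(v)
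\le\Bigl(\frac{2^q}k+(2k)^qJ\theta^{1/2}\Bigr)A\le\frac A{J^2}.
\end{equation*}
Thus $\omega_j\le J^{-2}$, and \eqref{eq_concentration} gives $\|d_j\|\le v/J$.

At most one $r_j$ lies in the open interval $(\theta^{1/2}r_*,\theta^{-1/2}r_*)$, and for this index \eqref{eq_concentration} gives $\|d_j\|\le v$. Hence $\|\sum_jd_j\|\le2v$, which is \eqref{eq_one_scale}. Lemma \ref{lemm_derivatives} and Minkowski's inequality now give \eqref{eq_local_bracket}, because $4+2q\le4q$.
\end{proof}

\subsection{Derivation of the Lyapunov inequality}

The It\^o correction of $V_I$ degenerates near the ends of $I$. We compensate with overlapping intervals. Condition \eqref{eq_Osgood}, which we assume in this subsection, allows us to fit infinitely many of them into a bounded interval.

Fix $\alpha<\beta$. Since $\sum_n1/L(2^{|n|})<\infty$, we can divide $(\alpha,\beta)$ into consecutive closed intervals $H_n$, $n\in\bZ$, of lengths $c_0/L(2^{|n|})$, for a suitable $c_0>0$. Put
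\begin{equation*}
I_n:=H_{n-1}\cup H_n\cup H_{n+1},\qquad w_n:=8^{-|n|}.
\end{equation*}
We have $|I_n|\le3D^2|H_{n\pm1}|$ and $\theta\le1/q$. Hence $H_n$ is at distance at least $\theta|I_n|$ from $\partial I_n$.

For bounded Borel $f$ on $[\alpha,\beta]$, define
\begin{gather*}
\cV(f):=\sum_nw_nV_{I_n}(f),\qquad \cQ(f):=\sum_nw_nQ_{I_n}(f),\qquad \cA(f):=\sum_nw_n\int_{H_n}(\kappa+\Phi(f)),\\
\cL(f):=\frac12\int_\alpha^\beta\varrho(f(\zeta))\,\partial_\zeta^2\cV(f)\rd\zeta,\qquad
\Gamma(f):=\int_\alpha^\beta\varrho(f(\zeta))\,|\partial_\zeta\cV(f)|^2\rd\zeta.
\end{gather*}
On $\{\sup|f|\le N\}$, the functional $V_I$ and its two derivatives are bounded by constants that do not depend on $I$ or $\zeta$. So all these quantities are finite. Note that $\cV\ge\cQ+\ep^2$ and that $\cQ$ does not depend on $\ep$. Since $w_{n-1}+w_n+w_{n+1}\le10w_n$, we also have
\begin{equation}\label{eq_overlap}
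\sum_nw_n\int_{I_n}(\kappa+\Phi(f))\le10\cA(f).
\end{equation}

The next lemma is a pathwise counterpart of the computation in \cite[Section 4.2]{HaWa22}.

\begin{lemm}\label{lemm_Ito}
Let $\eta_0\ge-\alpha$, $f_\eta:=X_N\lc{\cdot,\eta}$ and $\tau_N:=\inf\{\eta\ge\eta_0:\max_{[\alpha,\beta]}|f_\eta|\ge N\}$. Then
\begin{equation*}
\cV(f_{\eta\wedge\tau_N})-\cV(f_{\eta_0})-\int_{\eta_0}^{\eta\wedge\tau_N}\cL(f_{\eta'})\rd\eta',\qquad\eta\ge\eta_0,
\end{equation*}
is a continuous $(\cG_\eta)$-martingale with quadratic variation $\int_{\eta_0}^{\eta\wedge\tau_N}\Gamma(f_{\eta'})\rd\eta'$.
\end{lemm}

\begin{proof}
Before $\tau_N$ we have $\sigma_N(f_\eta)=\sigma(f_\eta)$ on $[\alpha,\beta]$, and all integrands below are bounded. Fix $I=I_n$. By \eqref{eq_increment}, for each $j$ and $\xi\in I^j$,
\begin{equation*}
\mathrm{d}\nabla_jf_\eta(\xi)=\frac12\int\nabla_je_\zeta(\xi)\,\sigma(f_\eta(\zeta))\,W(\mathrm{d}\zeta,\mathrm{d}\eta).
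\end{equation*}
Apply the scalar It\^o formula to $|\nabla_jf_\eta(\xi)|^2$ and to $\Phi(\nabla_jf_\eta(\xi))$, and integrate in $\xi$ by the stochastic Fubini theorem. For $V=Q_I$ and $V=S_I$ this gives
\begin{equation*}
\mathrm{d}V(f_\eta)=\frac12\int\sigma(f_\eta(\zeta))\,\partial_\zeta V(f_\eta)\,W(\mathrm{d}\zeta,\mathrm{d}\eta)
+\frac12\int\varrho(f_\eta(\zeta))\,\partial^2_\zeta V(f_\eta)\rd\zeta\rd\eta.
\end{equation*}
Since $S_I\ge\Phi(\ep)>0$ and $\psi\in C^2(0,\infty)$, a further use of It\^o's formula gives the same identity for $V=\psi(S_I)$. Multiply by $w_n$ and sum. The bounds that are uniform in $n$ justify the summation.
\end{proof}

\begin{lemm}\label{lemm_drift}
For every bounded Borel $f$,
\begin{equation}\label{eq_drift}
\cL(f)-q\frac{\Gamma(f)}{\cV(f)}\ge\cA(f).
\end{equation}
Moreover, there is $c>0$, depending on $\ep$, $\beta-\alpha$ and the quantities in Assumption \ref{assum_growth}, such that
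\begin{equation}\label{eq_rate}
\cA(f)\ge2c\,\cV(f)\,L\bigl(\sqrt{\cV(f)}\bigr)\qquad\text{whenever }\cV(f)\ge4\ep^2.
\end{equation}
\end{lemm}

\begin{proof}
We omit the argument $f$. Lemma \ref{lemm_derivatives}, \eqref{eq_rho} and \eqref{eq_overlap} give
\begin{equation*}
\cL\ge\sum_nw_n\Bigl(J\int_{H_n}\varrho(f)-\frac{q^3}2\int_{I_n}\varrho(f)\Bigr)\ge\Bigl(\frac JK-5Kq^3\Bigr)\cA.
\end{equation*}
Almost every $\zeta$ lies in exactly three of the $I_n$, and $w_nV_{I_n}\le\cV$. So \eqref{eq_local_bracket} gives
\begin{equation*}
\Gamma\le3K\sum_nw_n^2\cdot16q^2V_{I_n}\int_{I_n}(\kappa+\Phi(f))\le480Kq^2\,\cV\cA.
\end{equation*}
Since $J/K-485Kq^3\ge1$, this proves \eqref{eq_drift}.

For \eqref{eq_rate}, define $s_n\ge0$ by $\Phi(s_n)=|I_n|^{-1}\int_{I_n}\Phi(f)$. Jensen's inequality gives $|I_n|^{-1}\int_{I_n}f^2\le s_n^2$, so $Q_{I_n}\le4J\theta^{-J}s_n^2$. By \eqref{eq_doubling}, $S_{I_n}\le\Phi(\ep)+2^{q+1}\theta^{-J}\Phi(s_n)$. Since $\psi$ is increasing and concave with $\psi(0)=0$, we obtain
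\begin{equation*}
V_{I_n}\le\ep^2+C_1s_n^2,\qquad C_1:=(4J+2^{q+1})\theta^{-J}.
\end{equation*}
Suppose that $\cV\ge4\ep^2$, and put $p:=\sqrt{\cV/(12C_1)}$. As $\sum_nw_n\le2$, we have $\sum_nw_ns_n^2\ge6p^2$. Let $\cN:=\{n:s_n\ge2^{|n|}p\}$. The indices outside $\cN$ contribute at most $p^2\sum_n2^{-|n|}=3p^2$ to this sum. Hence
\begin{equation*}
\sum_{n\in\cN}w_ns_n^2\ge3p^2.
\end{equation*}
Choose $i\in\bN$ with $2^{-i}\le\ep/\sqrt{3C_1}$, so that $2^{-i}\le p$. For $n\in\cN$ we have both $L(s_n)\ge L(p)$ and $L(s_n)\ge D^{-i}L(2^{|n|})$. By \eqref{eq_overlap} and \eqref{eq_Phi},
\begin{equation*}
10\cA\ge\sum_{n\in\cN}w_n|I_n|\Phi(s_n)\ge\frac{c_0}q\sum_{n\in\cN}w_ns_n^2\frac{L(s_n)^2}{L(2^{|n|})}\ge\frac{3c_0}{qD^i}\,p^2L(p).
\end{equation*}
Since $p$ is a fixed multiple of $\sqrt\cV$, the doubling condition on $L$ gives \eqref{eq_rate}.
\end{proof}

\begin{rem}
The intensity of the noise contains two factors of $L$. In the last display, one of them compensates for the shortness of the intervals, which keeps $\xi$ bounded. The other is the growth rate of $\cV$, and it will keep $\eta$ bounded. Thus \eqref{eq_Osgood} is used once in each characteristic direction.
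\end{rem}

Put $g(v):=\int_{\sqrt v}^\infty\Phi(r)^{-1/2}\rd r$ for $v>0$. By \eqref{eq_Osgood} and \eqref{eq_Phi}, $g$ is finite and decreases to zero.

\begin{cor}\label{cor_survival}
Let $\eta_0\ge-\alpha$, $T>0$ and $v>4\ep^2$. Let $B\in\cG_{\eta_0}$ be an event on which $\lc{\beta,\eta_0}\in\cD$ and $\cV(X\lc{\cdot,\eta_0})\ge v$. Then, with $c$ as in \eqref{eq_rate},
\begin{equation*}
\bP\bigl(B\cap\{\lc{\beta,\eta_0+T}\in\cD\}\bigr)\le\Bigl(\frac{4\ep^2}v+\frac{g(v)}{cT}\Bigr)\bP(B).
\end{equation*}
\end{cor}

\begin{proof}
Use the notation of Lemma \ref{lemm_Ito}, and put $U_\eta:=\cV(f_\eta)$. Let
\begin{equation*}
B_N:=B\cap\Bigl\{\max_{\Delta\lc{\beta,\eta_0}}|X_N|<N\Bigr\},\qquad
\tau:=\tau_N\wedge(\eta_0+T)\wedge\inf\{\eta\ge\eta_0:U_\eta\le4\ep^2\}.
\end{equation*}
On $B_N\in\cG_{\eta_0}$ we have $U_{\eta_0}\ge v$, and $U$ stays in a fixed compact subset of $[4\ep^2,\infty)$ up to $\tau$. The drift of $1/U$ is $-U^{-2}(\cL-\Gamma/U)$, which is nonpositive by \eqref{eq_drift}. Hence
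\begin{equation*}
\bP(B_N\cap\{U_\tau\le4\ep^2\})\le\frac{4\ep^2}v\bP(B).
\end{equation*}
From \eqref{eq_Phi} we get, for $u>0$,
\begin{equation*}
-g'(u)=\frac1{2\sqrt{u\Phi(\sqrt u)}}\ge\frac1{2uL(\sqrt u)},\qquad
g''(u)\le\Bigl(\frac12+\frac q4\Bigr)\frac{|g'(u)|}u.
\end{equation*}
By Lemma \ref{lemm_drift}, the drift of $g(U)$ before $\tau$ therefore satisfies
\begin{equation*}
g'(U)\cL+\frac12g''(U)\Gamma\le-|g'(U)|\Bigl(\cL-q\frac\Gamma U\Bigr)\le-|g'(U)|\cA\le-c.
\end{equation*}
Since $g\ge0$, it follows that $c\,\bE[(\tau-\eta_0)\1_{B_N}]\le g(v)\bP(B)$. Thus
\begin{equation*}
\bP(B_N\cap\{\tau=\eta_0+T\})\le\frac{g(v)}{cT}\bP(B).
\end{equation*}
The event $B\cap\{\max_{\Delta\lc{\beta,\eta_0+T}}|X_N|<N\}$ is contained in the union of the two events just estimated. As $N\to\infty$, it increases to $B\cap\{\lc{\beta,\eta_0+T}\in\cD\}$.
\end{proof}

\section{Explosion and the Osgood criterion}\label{sec_expl}

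If $\sigma(\varphi)\equiv0$, then $X=\varphi$ is a global solution. Under Assumption \ref{assum_growth} this happens only when $\sigma(0)=0$ and the data vanish. Our second theorem says that there is no other exception.

\begin{theo}\label{theo_as}
Suppose that Assumptions \ref{assum_basic} and \ref{assum_growth} and condition \eqref{eq_Osgood} hold, and that $\sigma(\varphi)\not\equiv0$. Then, almost surely, $\sT(x)<\infty$ for all $x\in\bR$.
\end{theo}

\begin{proof}
The proof is in Appendix \ref{app_as}.
\end{proof}

The third theorem shows that explosion can happen arbitrarily soon.

\begin{theo}\label{theo_local}
Suppose that Assumptions \ref{assum_basic} and \ref{assum_growth} and condition \eqref{eq_Osgood} hold. If $t>0$ and $\sigma(\varphi)$ does not vanish identically on $\Delta(t,x)$, then $\bP(\sT(x)\le t)>0$.
\end{theo}

\begin{proof}
The proof is in Appendix \ref{app_local}.
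\end{proof}

\begin{cor}
Suppose that Assumptions \ref{assum_basic} and \ref{assum_growth} hold and that $\sigma(\varphi)\not\equiv0$. Let $\sT_*:=\inf_x\sT(x)$. Then
\begin{equation*}
\bP(\sT_*<\infty)=
\begin{cases}
1&\text{if }\int_1^\infty\mathrm{d}y/|\sigma(y)|<\infty,\\
0&\text{if }\int_1^\infty\mathrm{d}y/|\sigma(y)|=\infty.
\end{cases}
\end{equation*}
When the integral is finite, the following also hold.
\begin{itemize}
\item[(i)] If $\sigma(0)=0$ and the data have compact support, then $0<\sT_*<\infty$ a.s.
\item[(ii)] If $u_0$ and $v_0$ have a common period and $\sigma(u_0)\not\equiv0$, then $\sT_*=0$ a.s.
\end{itemize}
\end{cor}

\begin{proof}
The dichotomy follows from Theorem \ref{theo_as} and from Theorem \ref{theo_global} applied with $1\vee L$.

In (i), let the data be supported in $[-R,R]$. Each $X_N$ vanishes on every cone whose base misses $[-R,R]$, so $\sT(x)\ge|x|-R$. As $\sT$ is positive and continuous, $\sT_*>0$.

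In (ii), let $\sigma(u_0(x_0))\ne0$ and $t>0$, and choose a period $P>2t$. The events $\{\sT(x_0+iP)\le t\}$, $i\in\bZ$, depend on the noise in disjoint cones, so they are independent. They have the same probability, which is positive by Theorem \ref{theo_local}. Hence $\sT_*\le t$ a.s.
\end{proof}

\begin{rem}
For $\sigma(y)=|y|^\gamma$ the critical exponent is thus $1$, as against $3/2$ for the heat equation. For $a\ge0$, each of the coefficients
\begin{equation*}
y\log^a(e+|y|)\qquad\text{and}\qquad y\log(e+|y|)\bigl(\log\log(e^e+|y|)\bigr)^a
\end{equation*}
causes explosion if and only if $a>1$. The explosion proof uses both the upper and the lower bound in Assumption \ref{assum_growth}. It does not cover coefficients of faster than polynomial growth, or higher space dimensions.
\end{rem}

\appendix
\section{Appendix: Proofs of the three theorems}\label{app}

We use the following standard maximal inequality in both filtrations.

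\begin{lemm}\label{lemm_maximal}
Let $\Delta$ be a cone of height $T$, and let $S\subset\Delta$ be a deterministic Borel set. Let $h$ be an $(\cF_t)$- or $(\cG_\eta)$-predictable field that vanishes outside $S$ and satisfies $\sup_z\|h(z)\|_{16}\le1$. Then
\begin{equation*}
M(z,t):=\int_{\Delta(z)\cap\{s\le t\}}h\rd W
\end{equation*}
has a continuous version on $\Delta\times[0,T]$, and $\|\sup|M|\|_{16}\le C|S|^{1/4}$, where $C$ depends only on $T$.
\end{lemm}

\begin{proof}
If two parameter values are at distance $d$, the symmetric difference of their domains of integration has area at most $Cd$. By the Burkholder--Davis--Gundy and Minkowski inequalities, the corresponding increment of $M$ has $L^{16}$-norm at most $C(|S|\wedge d)^{1/2}\le C|S|^{1/4}d^{1/4}$. Since $16/4>3$ and $M(\cdot,0)=0$, Kolmogorov's continuity theorem gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{theo_global}: Global existence}\label{app_global}

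\begin{proof}[Proof of Theorem \ref{theo_global}]
Fix $z_0=(T,x_0)$ and put $\Delta:=\Delta(z_0)$. It suffices to prove that $z_0\in\cD$ a.s. The truncated coefficients satisfy the same growth bounds as $b$ and $\sigma$, and no constant below depends on $N$. Put $M_n:=\exp(2^n)$. For $n$ so large that $M_n>\max_\Delta|\varphi|$, let
\begin{equation*}
t_n:=T\wedge\inf\Bigl\{t\ge0:\max_{z\in\Delta}|\Theta_N(z,t)|\ge M_n\Bigr\}.
\end{equation*}

\underline{Moments between two levels.} Put $\ell_n:=L(M_{n+1})$ and $\chi(t):=\1_{\{t_n<t\le t_{n+1}\}}$. At points of $\Delta$ where $\chi=1$ we have $|X_N|\le M_{n+1}$, and hence
\begin{equation*}
|\sigma_N(X_N)|\le K\ell_n(1+|X_N|),\qquad |b_N(X_N)|\le K\ell_n^2(1+|X_N|).
\end{equation*}
For $\lambda>0$, let
\begin{equation*}
m:=\sup_{(t,x)\in\Delta}\bigl\|e^{-\lambda(t-t_n)}\chi(t)(1+|X_N(t,x)|)\bigr\|_{16}<\infty.
\end{equation*}
Use \eqref{eq_flow} at time $t_n$, and note that $1+|\Theta_N(z,t_n)|\le2M_n$. On $\{\chi(t)=1\}$ we may insert the factor $\chi$ in the integrals. The process $e^{\lambda t_n}\chi$ is predictable, so $e^{\lambda t_n}$ may be moved inside the stochastic integral. The Burkholder--Davis--Gundy and Minkowski inequalities give
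\begin{equation*}
m\le2M_n+CK\ell_nm\Bigl(\int_0^\infty se^{-2\lambda s}\rd s\Bigr)^{1/2}+K\ell_n^2m\int_0^\infty se^{-\lambda s}\rd s
\le2M_n+\Bigl(\frac{CK\ell_n}\lambda+\frac{K\ell_n^2}{\lambda^2}\Bigr)m.
\end{equation*}
Take $\lambda=C_0\ell_n$, where $C_0$ is large and depends only on $K$. Then $m\le4M_n$.

\underline{Time between two levels.} Put $\delta_n:=2^{n-1}/(C_0\ell_n)$, so that $e^{\lambda\delta_n}=M_n^{1/2}$. Let $\cK:=\{n:\ell_n\le M_n^{1/8}\}$ and $\chi'(t):=\chi(t)\1_{\{t\le t_n+\delta_n\}}$. For $n\in\cK$, the fields $\chi'\sigma_N(X_N)$ and $\chi'b_N(X_N)$ have $L^{16}$-norm at most $4KM_n^{7/4}$ at each point of $\Delta$. By Lemma \ref{lemm_maximal} and Minkowski's inequality,
\begin{equation*}
Z_n:=\max_{z\in\Delta}\Bigl|\frac12\int_{\Delta(z)}\chi'\{b_N(X_N)\rd z'+\sigma_N(X_N)\rd W\}\Bigr|
\quad\text{satisfies}\quad\|Z_n\|_{16}\le CM_n^{7/4}.
\end{equation*}
On the event $E_n:=\{t_{n+1}<T,\ t_{n+1}-t_n\le\delta_n\}$ we have $\chi'=\chi$, and therefore
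\begin{equation*}
Z_n=\max_{z\in\Delta}|\Theta_N(z,t_{n+1})-\Theta_N(z,t_n)|\ge M_n^2-M_n.
\end{equation*}
Hence $\bP(E_n)\le CM_n^{-4}$ for $n\in\cK$.

\underline{Summation over the levels.} Since $\int_{M_{n+1}}^{M_{n+2}}\frac{\mathrm{d}r}{rL(r)}\le2^{n+1}/\ell_n$, we have $\sum_n\delta_n=\infty$. The indices outside $\cK$ contribute at most $C\sum_n2^nM_n^{-1/8}<\infty$. So for each large $n_1$ there is $n_2$ with
\begin{equation*}
\sum_{n\in\cK,\ n_1\le n<n_2}\delta_n>T.
\end{equation*}
Take $N>M_{n_2}$. If none of the corresponding events $E_n$ occurs, then $t_{n_2}=T$, and so $\max_\Delta|X_N|\le M_{n_2}<N$. Thus $\bP(z_0\notin\cD)\le C\sum_{n\ge n_1}M_n^{-4}$. Let $n_1\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{theo_as}: Almost sure explosion}\label{app_as}

Almost surely, a continuous martingale and its quadratic variation have the same intervals of constancy. We apply this fact to stochastic integrals of $\sigma_N(X_N)$, on the events where $X=X_N$ on the cone in question. One consequence is that, for each $z$,
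\begin{equation}\label{eq_inactive}
\text{$X=\varphi$ on $\Delta(z)$, almost surely on the event $\{z\in\cD,\ \sigma(X)=0\text{ on }\Delta(z)\}$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{theo_as}]
Let $\Omega_\infty:=\{\cD=\bH\}$. We have to show that $\bP(\Omega_\infty)=0$. Fix rational numbers $\alpha<\beta$, $\eta_0\ge-\alpha$ and $v>0$, and put
\begin{equation*}
B:=\{\lc{\beta,\eta_0}\in\cD,\ \cQ(X\lc{\cdot,\eta_0})\ge v\}.
\end{equation*}
This event does not depend on $\ep$. Letting $T\to\infty$ in Corollary \ref{cor_survival} gives $\bP(B\cap\Omega_\infty)\le4\ep^2/v$ for all small $\ep$. Hence $\bP(B\cap\Omega_\infty)=0$.

Thus, almost surely on $\Omega_\infty$, we have $\cQ(X\lc{\cdot,\eta})=0$ for all rational $\eta\ge-\alpha$. By continuity,
\begin{equation*}
X\lc{\xi+\theta|I_n|,\eta}=X\lc{\xi,\eta}\qquad\text{for all }n\in\bZ,\ \xi\in I_n^1,\ \eta\ge-\alpha.
\end{equation*}
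Countably many of the intervals $[\xi,\xi+\theta|I_n|]$ cover $(\alpha,\beta)$. For each of them the martingale \eqref{eq_increment} is constant, so its quadratic variation vanishes. Therefore $\sigma(X\lc{\xi,\eta})=0$ for $\alpha<\xi<\beta$ and $\eta\ge-\alpha$, almost surely on $\Omega_\infty$.

As $\alpha<\beta$ range over the rationals, these strips cover the interior of $\bH$. So $\sigma(X)\equiv0$ almost surely on $\Omega_\infty$. If $\bP(\Omega_\infty)>0$, then \eqref{eq_inactive} gives $\sigma(\varphi)\equiv0$, contrary to the hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{theo_local}: Explosion in a given cone}\label{app_local}

We use a change of measure in a thin strip to make $\cV$ large, and then apply Corollary \ref{cor_survival}.

\begin{proof}[Proof of Theorem \ref{theo_local}]
Let $z=(t,x)$, and suppose for a contradiction that $z\in\cD$ a.s.

\underline{Choice of a starting segment.} By \eqref{eq_inactive} and continuity, there is an interior point of $\Delta(z)$ at which $\sigma(X)\ne0$ with positive probability. The function $\sigma$ vanishes at most at zero, and we may replace $(X,\varphi,\sigma,W)$ by $(-X,-\varphi,\sigma(-\,\cdot),-W)$. We can therefore find $y_0\in\bR$, $\delta\in(0,1)$, $R>|y_0|+\max_{\Delta(z)}|\varphi|$, and a segment $\{\lc{\xi,\eta_0}:\alpha\le\xi\le\beta\}$ with $\alpha<\beta$ in the interior of $\Delta(z)$, such that $\sigma$ has no zero in $[y_0,\infty)$ and the event
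\begin{equation*}
B:=\{|X|<R\text{ on }\Delta\lc{\beta,\eta_0}\}\cap\{X\lc{\xi,\eta_0}\ge y_0+2\delta\text{ for all }\xi\in[\alpha,\beta]\}\in\cG_{\eta_0}
\end{equation*}
has positive probability.

Choose $T>0$ with $\lc{\beta,\eta_0+2T}\in\Delta(z)$. Define $\cV$ on $[\alpha,\beta]$ with $\ep=1$, and choose $v>4$ with $4/v+g(v)/(cT)\le1/2$. Next choose $\Lambda>0$ so large that
\begin{equation}\label{eq_slope}
\cV(f)\ge v\quad\text{whenever}\quad\sup_{\xi\in[\alpha,\beta]}|f(\xi)-\Lambda(\xi-\alpha)|\le R+2.
\end{equation}
This is possible because such an $f$ satisfies $\nabla_1f\ge\Lambda\theta|I_0|-2(R+2)$ on $I_0^1$. Finally, fix $N>R+2+\Lambda(\beta-\alpha)$. On $B$ we have $X=X_N$ on $\Delta\lc{\beta,\eta_0}$, by Lemma \ref{lemm_local}.

\underline{Change of measure.} For $s\in(0,T]$, put
\begin{equation*}
S:=\Delta\lc{\beta,\eta_0+s}\cap\{\eta>\eta_0\},\qquad S':=S\cap\{\xi\ge\alpha\},\qquad
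h:=\frac{2\Lambda}{s\,\sigma(X_N)}\1_{S'\cap\{y_0\le X_N\le N\}},
\end{equation*}
with $h=0$ where the indicator vanishes. The field $h$ is bounded and $(\cG_\eta)$-predictable. By Girsanov's theorem, $\mathrm{d}\widetilde W:=\mathrm{d}W-h\rd z'$ is a $(\cG_\eta)$-white noise under a measure $\widetilde\bP$ that is equivalent to $\bP$ and agrees with it on $\cG_{\eta_0}$. For $z'\in S$,
\begin{equation}\label{eq_Girsanov}
X_N(z')=\widehat\Theta_N(z',\eta_0)+\frac\Lambda s\bigl|\Delta(z')\cap S'\cap\{y_0\le X_N\le N\}\bigr|+M(z'),
\end{equation}
where $M(z'):=\frac12\int_{\Delta(z')\cap S}\sigma_N(X_N)\rd\widetilde W$.

Lemma \ref{lemm_maximal}, applied under $\widetilde\bP$, gives $\widetilde\bP(\sup_S|M|>\delta)\le Cs^4$, with $C$ independent of $s$. Fix $s$ so small that $Cs^4<\bP(B)$ and that $|G(\eta)-G(\eta_0)|\le\delta$ for $\eta\in[\eta_0,\eta_0+s]$. Then
\begin{equation*}
B':=B\cap\Bigl\{\sup_S|M|\le\delta\Bigr\}\in\cG_{\eta_0+s}
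\end{equation*}
has positive probability under $\widetilde\bP$, and hence under $\bP$.

\underline{Conclusion.} We work on $B'$. By \eqref{eq_forward_lc}, $|\widehat\Theta_N(\cdot,\eta_0)|\le R+\delta$ on $S$, and $\widehat\Theta_N(\cdot,\eta_0)\ge y_0+\delta$ on $S'$. The middle term in \eqref{eq_Girsanov} lies in $[0,\Lambda(\beta-\alpha)]$. Hence $|X_N|<N$ on $S$ and $X_N\ge y_0$ on $S'$.

It follows that $X=X_N$ on $\Delta\lc{\beta,\eta_0+s}$. It also follows that the middle term equals $\Lambda(\xi-\alpha)$ at $\lc{\xi,\eta_0+s}$, for $\xi\in[\alpha,\beta]$. By \eqref{eq_slope}, $\cV(X\lc{\cdot,\eta_0+s})\ge v$ on $B'$. Corollary \ref{cor_survival}, applied at $\eta_0+s$, now gives
\begin{equation*}
\bP(\lc{\beta,\eta_0+s+T}\notin\cD)\ge\frac12\bP(B')>0.
\end{equation*}
This point lies in $\Delta(z)$, which contradicts the assumption that $z\in\cD$ a.s.
\end{proof}

\end{document}
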